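# The extinction profile of fast diffusion without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<m<\frac{n-2}{n}$, King's self-similar solution with anomalous exponent is the expected extinction profile of rapidly decaying solutions of $u_t=\Delta u^m$. This was known for radial solutions and for the conformal exponent $m_s=\frac{n-2}{n+2}$. We prove it for every $m>m_s$ without symmetry, under a sharp decay condition, uniformly in relative error and with a power rate. For every $m<m_s$ we show that the general statement is false, although King's solution is stable. We also show that for $m<m_s$ it gives the exact extinction rate and profile of the Dirichlet problem, for an open set of data in every smooth bounded domain and for all radial data in a ball.

## 1. Introduction

Let $n\ge3$ and $0<m<m_c:=\frac{n-2}{n}$. We study nonnegative solutions of
$$u_t=\Delta u^m\quad\text{in }\Omega\times(0,\infty),\qquad u(\cdot,0)=u_0. \tag{1.1}$$
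Either $\Omega=\mathbb R^n$, or $\Omega$ is a smooth bounded domain and $u=0$ on $\partial\Omega$. Put
$$m_s=\tfrac{n-2}{n+2},\quad p=\tfrac1m,\quad \mu=\tfrac1{1-m},\quad \nu=2\mu-2,\quad \nu'=n-2-\nu>0,\quad q_*=\tfrac n{2\mu}>1 .$$

King [K1] predicted the following, and Peletier and Zhang [PZ] proved it (see also [V, Ch. 7]). There are an exponent $\beta=\beta(n,m)>-\frac12$ and a smooth, positive, radial, strictly decreasing function $F$ such that
$$U_{\xi,\lambda,T}(x,t)=(T-t)^\mu\ell^{-2\mu}F\Big(\frac{x-\xi}{\ell}\Big),\qquad \ell=\ell(t)=\lambda(T-t)^{-\beta},$$
solves the equation, and $|y|^{(n-2)p}F(y)$ has a positive limit at infinity. The exponent $\beta$ has the sign of $m-m_s$. We call these functions *King solutions*. The basic question is whether they describe how general solutions vanish.

### Previous results

* Galaktionov and Peletier [GP] proved convergence to a King solution for a class of rapidly decaying **radial** solutions in $\mathbb R^n$.
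* Del Pino and Sáez [dPS] treated nonradial data for the **single exponent** $m=m_s$, where the equation is the conformally invariant Yamabe flow. König and Yu [KY] obtained the rate there.
* Data with tails of order $|x|^{-2\mu}$ can converge to other profiles: Barenblatt solutions [DS, BBDGV], the separable solutions studied by Fila and Winkler [FW], and further self-similar solutions [HK]. These results assume that the datum is already close to the profile at infinity.
* In bounded domains, extinction is asymptotically separable for $m>m_s$ [BH, BF1, CMS]. For $m=m_s$ see [GK, SWZ, JX]. For $m<m_s$ there are formal asymptotics [K2] and the estimates of Bonforte and Figalli [BF2], which they describe as essentially the only results in this range. To our knowledge the extinction rate and profile had not been established even in a ball.

### New results

Let $X$ be the closure of $C_c^\infty(\mathbb R^n)$ in the weak Lebesgue space $L^{q_*,\infty}$. It contains the scale-invariant space $L^{q_*}$ and all bounded functions that are $o(|x|^{-2\mu})$ at infinity. Below, $c_0>0$ depends only on $n$ and $m$.

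**Theorem 1.** *Let $m_s<m<m_c$, $\Omega=\mathbb R^n$, $0\le u_0\in X$ and $u_0\not\equiv0$. Let $T$ be the extinction time. Then there is $\lambda>0$ such that, with $\xi=0$,*
$$\sup_{x\in\mathbb R^n}\Big|\frac{u(x,t)}{U_{\xi,\lambda,T}(x,t)}-1\Big|=O\big((T-t)^{c_0}\big)\qquad\text{as }t\uparrow T. \tag{1.2}$$

The Barenblatt solutions show that $o(|x|^{-2\mu})$ cannot be replaced by $O(|x|^{-2\mu})$. The range of $m$ is also sharp.

**Theorem 2.** *Let $0<m<m_s$ and $\Omega=\mathbb R^n$.*

(i) *For each King solution $U$ with positive extinction time there is $\varepsilon>0$ with the following property. If $u_0\ge0$ and $|u_0-U(\cdot,0)|\le\varepsilon(1+|x|)^{-n}$, then (1.2) holds for some $\xi,\lambda,T$.*

(ii) *There are $0\le u_0\in C_c^\infty$, points $\xi\ne\xi'$ and $\lambda,T>0$ such that*
$$\|(u-U_{\xi,\lambda,T}-U_{\xi',\lambda,T})(t)\|_\infty=o(\|u(t)\|_\infty)\qquad\text{as }t\uparrow T .$$
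*Since $\ell(t)\to0$, this solution is not asymptotic to any King solution.*

Together with [dPS], these theorems show that **King solutions attract all nontrivial solutions with bounded, compactly supported data if and only if $m\ge m_s$.**

Let $\Gamma(x)=c_n|x|^{2-n}$ be the Newtonian kernel and $G$ the Green function of $\Omega$.

**Theorem 3.** *Let $0<m<m_s$ and let $\Omega$ be smooth and bounded. Let $\mathcal A$ be the set of bounded $u_0\ge0$ for which there are $\xi\in\Omega$ and $\lambda,T>0$ such that, uniformly in $\Omega$,*
$$u(x,t)=\Big(1+O\big((T-t)^{c_0}\big)\Big)\Big(\frac{G(x,\xi)}{\Gamma(x-\xi)}\Big)^{1/m}U_{\xi,\lambda,T}(x,t)\qquad\text{as }t\uparrow T. \tag{1.3}$$
*Within the set of bounded nonnegative data:*

(i) *$\mathcal A$ is open in the $L^q$ norm for $n/2<q\le\infty$.*

(ii) *$\mathcal A$ is dense in the $L^q$ norm for $1\le q<q_*$, in particular for $q=1+m$. The point $\xi$ can be placed in any prescribed open subset of $\Omega$.*

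(iii) *If $\Omega$ is a ball, $\mathcal A$ contains every nonzero radial datum.*

These solutions concentrate at a point, and $\|u(t)\|_\infty\sim c\,(T-t)^{(1+2\beta)/(1-m)}$. We do not classify all solutions for $m<m_s$, and we do not determine the best $c_0$.

### Method

We work with the potential $W=(-\Delta)^{-1}u$. For $m>m_s$, moving spheres and a Pohozaev identity show that $W$ becomes radial at a power rate. This alone does not allow the intersection counting of [GP], because arbitrarily small errors can create intersections. The main new step is a quantitative Sard argument which restores the counting for *almost every* King solution. A spectral gap, valid for all $m<m_c$, gives stability and the rate.

We borrow several ideas: comparison of potentials [KM], moving spheres [LZ] and their use for the Yamabe flow [Y, dPS], monotone Rayleigh quotients [BH, BF2], and convergence by counting sign changes [CM, GP].

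## 2. Preliminaries

Write $v=u^m$. The letters $c,C$ denote positive constants, and $A\asymp B$ means $cB\le A\le CB$. A bar denotes the mean over spheres centred at $0$.

We use the following standard facts.

**(F1)** Solutions exist, are unique and ordered, and pass to increasing limits of data [HP, V]. Bounded solutions are smooth and positive in $\Omega\times(0,T)$, where $T$ is the extinction time [BV]. They are analytic in $x$ there [Fr]. Where $u$ lies between two positive constants, interior estimates bound all its derivatives.

**(F2)** For $t>t_0$, the function $(t-t_0)^{1-\mu}v(x,t)$ is nonincreasing in $t$ [BC].

**(F3)** In $\mathbb R^n$ one has $T\le C\|u_0\|_{L^{q_*,\infty}}^{1-m}$ [V, Ch. 5], and $\int_{B_r}u(t)\le C(T-t)^\mu r^{n-2\mu}$ [HP]. If $m>m_s$, then [V, Ch. 5]
$$\|u(t)\|_\infty\le Ch^{-n\vartheta}\Big(\int u(t-h)^{1+m}\Big)^{2\vartheta},\qquad \vartheta^{-1}=2(1+m)-n(1-m).$$

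### The potential

Suppose $u_0$ is bounded, and that $u_0\le C(1+|x|)^{-2\mu}$ if $\Omega=\mathbb R^n$. The latter bound persists, by comparison with a Barenblatt solution. Define
$$W(x,t)=\int_t^\infty v(x,t')\,dt'.$$
Then $W$ vanishes on $\partial\Omega$ or at infinity, and
$$-\Delta W=u=(-W_t)^p. \tag{2.1}$$
So $W$ is the Green or Newtonian potential of $u$.

Call $Z$ a supersolution if $-\Delta Z\ge(-Z_t)_+^p$, and a subsolution if the reverse inequality holds. Before the extinction time, $W$ obeys the **comparison principle** with such functions on any space-time region, given the ordering on the parabolic boundary and at infinity. Indeed, at a maximum of $W-Z-\eta t$ off the parabolic boundary, with $\eta>0$, one has $-Z_t>v$ and $-\Delta Z\le v^p$. This is impossible for a supersolution. Subsolutions are treated in the same way.

Adding a time-independent superharmonic function to a solution gives a supersolution, and subtracting one gives a subsolution.

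Integrating (F2) gives, at each $x$,
$$v(t)\le\frac{\mu W(t_0)}{t-t_0},\qquad\text{and}\qquad W(t)\le C(T-t)v(t)\ \text{ for }T/2\le t<T. \tag{2.2}$$
For $0<h\le(t-t_0)/2$ it also gives
$$\Big(1-\frac{Ch}{t-t_0}\Big)\frac{W(t)-W(t+h)}h\le v(t)\le\Big(1+\frac{Ch}{t-t_0}\Big)\frac{W(t-h)-W(t)}h. \tag{2.3}$$

**Lemma 2.1.** *If $\Omega=\mathbb R^n$, $0\le u_0\in X$ and $t_0>0$, then $v\le C(1+|x|)^{2-n}$ for $t\ge t_0$.*

*Proof.* By (F3) we can choose $0\le\zeta\in C_c^\infty$ such that the solution with datum $(u_0-\zeta)_+$ vanishes by time $t_0/2$. Let $u_{0,j}\uparrow u_0$ be nonnegative, bounded and compactly supported. Let $W_j$ and $W_j'$ correspond to the data $u_{0,j}$ and $(u_{0,j}-\zeta)_+$.

Comparison gives $W_j\le W_j'+\Gamma*\zeta$. Hence $W_j(t_0/2)\le\Gamma*\zeta$. Apply (2.2) and let $j\to\infty$. ∎

### The King potential

Let $k=\Gamma*F$, $y=(x-\xi)/\ell$ and $\gamma=\mu+\nu\beta$. Set
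$$K_{\xi,\lambda,T}=\Gamma*U_{\xi,\lambda,T}=(T-t)^\mu\ell^{-\nu}k(y)=\lambda^{-\nu}(T-t)^\gamma k(y).$$
Then $V:=-K_t=U^m$ and $k\asymp F^m\asymp(1+|y|)^{2-n}$. Evaluating at $y=0$ shows that $\gamma>0$.

Put $\Phi(s)=e^{\nu s}k(e^s)$, $\psi=\log\Phi$ and $b=\nu'-\nu$. Equation (2.1) becomes
$$\Phi''+b\Phi'-\nu\nu'\Phi+(\mu\Phi+\beta\Phi')^p=0. \tag{2.4}$$
By Newton's formula for radial potentials, $\psi'\to\nu$ at $-\infty$ and $\psi'\to-\nu'$ at $+\infty$, both exponentially fast. By (2.4), $\psi''$ is bounded. It follows that
$$V\asymp \frac K{T-t},\qquad |V_t|\le\frac{CV}{T-t}. \tag{2.5}$$

Taking $h=\sqrt\varepsilon\,(T-t)$ in (2.3) and using (2.5) gives the next lemma.

**Lemma 2.2.** *Let $T/2\le t<T$, $A>0$ and $\varepsilon\le\frac14$. If $|W-AK|\le\varepsilon AK$ at $(x,t')$ whenever $|t'-t|\le(T-t)/2$, then $|v-AV|\le C\sqrt\varepsilon\,AV$ at $(x,t)$.*

**Lemma 2.3.** *$\Phi$ has exactly one critical point, a nondegenerate maximum.*

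*Proof.* Let $\Phi_*$ be the positive equilibrium of (2.4). Since $\Phi$ is not constant, each critical point is a nondegenerate maximum above $\Phi_*$ or a nondegenerate minimum below $\Phi_*$. By the limits of $\psi'$, there are finitely many.

In the phase plane $(\Phi,\Phi')$, the first increasing arc is a graph over $(0,\Phi_1)$, where $\Phi_1$ is the first maximum. Any later increasing arc starts below this graph and cannot meet it. So every later maximum is smaller than the first. The same argument for the last decreasing arc shows that every earlier maximum is smaller than the last. Hence there is only one maximum. ∎

We rescale $F$ so that this maximum is at $s=0$. Then
$$-\operatorname{sign}(s)\,\psi'(s)\ge c\min(|s|,1). \tag{2.6}$$

## 3. Stability

In this section $m\in(0,m_c)$ is arbitrary.

### The linearized equation

The linearization of (2.1) at $K_{0,1,0}$ is $pV^{p-1}f_t=\Delta f$. Write $f=(-t)^\gamma h(y,\tau)$ with $\tau=-\log(-t)$. Then $h_\tau=Lh$, where
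$$Lh=a^{-1}\Delta h+\beta y\cdot\nabla h+\gamma h=\frac{\operatorname{div}(\omega\nabla h)}{a\omega}+\gamma h,\qquad a=pF^{1-m},\quad \omega=\exp\Big(\beta\int_0^{|y|}ra\,dr\Big).$$
We have $a\asymp(1+|y|)^{-(n-2)(p-1)}$ and $(n-2)(p-1)>2$. Hence $\omega\asymp1$, and $\dot H^1(\mathbb R^n)$ embeds compactly in $\mathcal H=L^2(a\omega\,dy)$. So $L$, with form domain $\dot H^1$, is self-adjoint with discrete spectrum.

Differentiating $K$ in $T$, $\lambda$ and $\xi_i$ gives the eigenfunctions
$$F^m,\qquad \nu k+y\cdot\nabla k,\qquad \partial_ik,$$
with eigenvalues $1$, $0$ and $-\beta$.

**Lemma 3.1.** *On the orthogonal complement of these $n+2$ functions, $L\le-\Lambda$ for some $\Lambda>0$.*

*Proof.* Decompose into spherical harmonics. By the min-max principle, each eigenvalue, counted from the top, strictly decreases with the degree.

*Degree 0.* The function $F^m$ is positive, and $\nu k+rk'=r^{-\nu}\Phi'(\log r)$ has exactly one zero. By Sturm's oscillation theorem, $1$ and $0$ are the two top eigenvalues.

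*Degree 1.* Since $k'<0$, the top eigenvalue is $-\beta$. The second is smaller than the second radial eigenvalue, which is $0$.

*Degree at least 2.* The function $A(r)=-k'(r)/r$ is $1/n$ times the mean of $F$ over $B_r$. Thus $A>0$ and $A'<0$. Let $h=-y_1\partial_2k=A\,y_1y_2\in\dot H^1$. From $L\partial_2k=-\beta\partial_2k$ we get
$$Lh=-2a^{-1}\partial_{12}k=2a^{-1}r^{-1}A'\,y_1y_2 .$$
Test this identity with the top eigenfunction $e(r)y_1y_2$ of degree 2, where $e>0$. Its eigenvalue must be negative. ∎

### The nonlinear equation

Fix $\theta$ with $\max\{nm,\frac{n-2}2\}<\theta<n-2$. Put $\theta'=n-2-\theta$ and $\Psi(y)=(1+|y|^2)^{-\theta/2}$. Then $\Psi$ is superharmonic, $\theta p>n$, and $\theta(p-1)>2$.

We treat three settings together:

* (a) $D=\Omega=\mathbb R^n$.
* (b) $m<m_s$ and $D=\Omega$ is bounded.
* (c) $m<m_s$, $\Omega=\mathbb R^n$, $D$ is a half-space, and $u$ is invariant under the reflection $\mathsf r$ in $\partial D$.

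For $K=K_{\xi,\lambda,T}$ with $\xi\in D$ and $t<T$, define the scale-invariant quantities
$$d(K,t)=\sup_{x\in D}\frac{|W-K|(x,t)}{(T-t)^\mu\ell^{-\nu}\Psi(y)},\qquad R(K,t)=\frac{\operatorname{dist}(\xi,\partial D)}{\ell(t)}.$$
In setting (a), $R=\infty$.

**Proposition 3.2.** *There are $\varepsilon_0,c,C>0$, depending only on $n,m$, with the following property. Suppose $K_0=K_{\xi_0,\lambda_0,T_0}$ satisfies*
$$d(K_0,t_0)\le\varepsilon\le\varepsilon_0,\qquad R(K_0,t_0)^{-\theta'}\le\varepsilon^2. \tag{3.1}$$
*Then there is $K=K_{\xi,\lambda,T}$, where $T$ is the extinction time of $u$, such that*
$$d(K,t)=O((T-t)^c),\qquad |T-T_0|\le C\varepsilon(T_0-t_0),\qquad |\xi-\xi_0|\le C\varepsilon\lambda_0(T_0-t_0)^{-\beta}.$$

*Proof.* By scaling and translation, assume $K_0=K_{0,1,0}$ and $t_0=-1$.

*Step 1: an a priori bound.* Let $Z$ be $\Psi(x)$ or $|x|^{-\theta}$. Put $\hat Z=Z$ in (a) and (b), and $\hat Z=Z+2Z\circ\mathsf r$ in (c). In $D$ we have $Z\le\hat Z\le3Z$ and $-\Delta\hat Z\ge-\Delta Z$.

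For $t\ge-1$ we have $K_0\le C|x|^{2-n}$ and $|\partial_rK_0|\le C|x|^{1-n}$. On $\partial D$, with outer normal $\mathbf n$, this gives
$$|W-K_0|\le C\varepsilon^2\hat Z\ \text{ in (b)},\qquad |\partial_{\mathbf n}(W-K_0)|\le C\varepsilon^2\partial_{\mathbf n}\hat Z\ \text{ in (c)}. \tag{3.2}$$
In (c) we used $\partial_{\mathbf n}W=0$ and $\partial_{\mathbf n}\hat Z=|\partial_{\mathbf n}Z|>0$; there (3.2) excludes boundary extrema in the comparison argument. Comparison with $K_0\pm\varepsilon\hat\Psi$ yields
$$|W-K_0|\le3\varepsilon\Psi(x)\quad\text{in }D, \tag{3.3}$$
as long as $t<0$ and $u$ has not vanished. In particular, for fixed $\delta>0$ and small $\varepsilon$, $u$ has not vanished at time $-\delta$.

*Step 2: linearization.* Fix $\delta\in(0,\frac12)$. Consider any sequence of solutions $W_j$ and sets $D_j$ satisfying (3.1) with $\varepsilon_j\to0$. Constants in Steps 2 and 3 do not depend on $\delta$ or on the sequence.

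By (3.3), (2.3) and (F1), $v_j\to V$ smoothly on compact subsets of $\mathbb R^n\times(-1,0)$. The functions $f_j=(W_j-K_0)/\varepsilon_j$ solve $a_j\partial_tf_j=\Delta f_j$, where $a_j=(v_j^p-V^p)/(v_j-V)$. A subsequence therefore converges locally uniformly to a solution $f$ of the linearized equation with $|f|\le3\Psi(x)$.

The corresponding function $h$ is given by its eigenfunction expansion. To see this, test the equation with an eigenfunction $e$ cut off at radius $\rho$. By Hardy's inequality the error is at most a constant times $\|h/|y|\|_{L^2(|y|>\rho)}\|e\|_{\dot H^1}$. This tends to zero because $\theta>\frac{n-2}2$.

By Lemma 3.1 we can write $f=f^0+f^1$. Here $f^0$ is the derivative of $K_{\xi,\lambda,T}$ in a parameter direction $\mathbf p$ with $|\mathbf p|\le C$, and $\|h^1(\tau)\|_{\mathcal H}\le Ce^{-\Lambda\tau}$. Interior estimates give
$$|f^1|\le C_\rho(-t)^{\gamma+\Lambda}\qquad\text{for }|y|\le\rho,\ -\tfrac12\le t<0. \tag{3.4}$$

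*Step 3: the tail.* Let $K^j$ have parameters $(0,1,0)+\varepsilon_j\mathbf p$, and put $z_j=(W_j-K^j)/\varepsilon_j$. Then $z_j\to f^1$ locally uniformly, and $|z_j(\cdot,-\frac12)|\le C\Psi$.

For large $j$ and $-\frac12\le t\le-\delta$, (2.2) and (3.3) give
$$v_j(t)\le\mu W_j(2t)/(-t)\le C(-t)^{\gamma-1}\Psi(y)\quad\text{in }D_j.$$
The same bound holds for $-\partial_tK^j$. Hence $\tilde a_j\partial_tz_j=\Delta z_j$, where
$$0<\tilde a_j\le C(-t)|x|^{-2}|y|^{2-\theta(p-1)}.$$

Recall that $-\Delta|x|^{-\theta}=\theta\theta'|x|^{-\theta-2}$ and $\theta(p-1)>2$. So for $Z=|x|^{-\theta}$, the function $(-t)^{\gamma+\Lambda-\beta\theta}\hat Z$ is a strict supersolution of this linear equation in $|y|>\rho$, for some $\rho=\rho(n,m)$.

For large $j$, a fixed multiple of it dominates $\pm z_j$ at $t=-\frac12$ and, by (3.4), on $|y|=\rho$. It also dominates the boundary data on $\partial D_j$, since (3.2) holds for $K^j$ too. The maximum principle and (3.4) give, for large $j$,
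$$d(K^j,-\delta)\le C_2\delta^\Lambda\varepsilon_j .$$

*Step 4: iteration.* Fix $\delta$ with $C_2\delta^\Lambda<\frac12$, and with $\delta^\beta\ge4$ if $\beta<0$. Arguing by contradiction, Steps 2 and 3 show the following for small $\varepsilon_0$. Under (3.1) there is $K_1$, with parameters within $C\varepsilon$ of $(0,1,0)$, such that $d(K_1,-\delta)\le\varepsilon/2$. In (b) and (c) we also have $R(K_1,-\delta)\ge2R(K_0,-1)$.

Thus (3.1) holds at time $-\delta$ with $q\varepsilon$ in place of $\varepsilon$, where $q=\max\{\frac12,2^{-\theta'/2}\}$. Iterating gives times $t_i$ and potentials $K_i$ with $T_i-t_i\asymp\delta^i$ and
$$\delta^{-i}|T_{i+1}-T_i|+|\log(\lambda_{i+1}/\lambda_i)|+\delta^{\beta i}|\xi_{i+1}-\xi_i|\le C\varepsilon q^i .$$
Let $T=\lim T_i$ and $\lambda=\lim\lambda_i$. Let $\xi=\lim\xi_i$ if $\beta\le0$, and $\xi=\xi_0$ if $\beta>0$.

In both cases $\delta^{\beta i}|\xi_i-\xi|\le C\varepsilon q_1^i$ for some $q_1\in[q,1)$. Hence $|K_i-K|\le C\varepsilon q_1^iK$ on $[t_i,t_{i+1}]$. Combined with (3.3) at step $i$, this gives $d(K,t)\le C\varepsilon q_1^i$ on that interval. Finally, $u(t_i)\not\equiv0$ and $W\to0$ as $t\uparrow T$, so $T$ is the extinction time. ∎

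**Proposition 3.3.** *Under (3.1), the asymptotics (1.2) hold in setting (a), and (1.3) holds in setting (b). In setting (c), $\sup_D|u-U|=o(\|U\|_\infty)$, where $U=-\Delta K$.*

*Proof.* Write $\epsilon$ for any quantity that is $O((T-t)^c)$ with $c=c(n,m)>0$.

For $|y|\le(T-t)^{-c}$ with $c$ small, Proposition 3.2 gives $W=(1+\epsilon)K$. By Lemma 2.2, $u=(1+\epsilon)U$ there. In all of $D$, (2.2) gives $u\le C\|U\|_\infty\Psi(y)^p$. Since $\theta p>n$,
$$|u-U|\le\epsilon\,\|U\|_\infty(1+|y|)^{-n-c}\quad\text{in }D. \tag{3.5}$$
This settles (c).

In (a) and (b), (3.5) holds on all of $\mathbb R^n$ if we extend $u$ by zero. Convolving gives $\Gamma*u=(1+\epsilon)K$. Lemma 2.2 now settles (a).

In (b), let $M=\int U$ and $H(x,z)=\Gamma(x-z)-G(x,z)$. Fix a ball $B=B(\xi,2r_0)\Subset\Omega$. Note that $\ell=\epsilon$, that $M\le CK$ in $\Omega$, and that $K=(1+\epsilon)M\Gamma(x-\xi)$ for $|x-\xi|\ge\sqrt\ell$.

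For $x\in B$, (3.5) gives $W=(1+\epsilon)K-MH(x,\xi)$. Also $M=K/\Gamma(x-\xi)+\epsilon K$; for $|x-\xi|\le\sqrt\ell$ this holds because both $M$ and $K/\Gamma$ are $\epsilon K$. Since $G(x,\xi)/\Gamma(x-\xi)\ge c$ in $B$, we obtain
$$W=(1+\epsilon)\frac{G(x,\xi)}{\Gamma(x-\xi)}K. \tag{3.6}$$

For $x\notin B$, Harnack's inequality gives $G(x,z)=G(x,\xi)(1+O(|z-\xi|))$ when $|z-\xi|<r_0$. When $|z-\xi|\ge r_0$ we have $u(z)\le\epsilon M$. Moreover $\int G(x,z)\,dz\le CG(x,\xi)$ by Hopf's lemma. Hence $W=(1+\epsilon)MG(x,\xi)$, which is (3.6) again.

Lemma 2.2 turns (3.6) into (1.3). ∎

## 4. Asymptotic symmetry for $m>m_s$

Assume the hypotheses of Theorem 1. By Lemma 2.1 we may shift time so that $u$ is smooth and positive on $\mathbb R^n\times[0,T)$, with
$$v,\,W\le C(1+|x|)^{2-n},\qquad u\le C(1+|x|)^{-n-\kappa} \tag{4.1}$$
for some $\kappa\in(0,1)$. Constants may now depend on $u$. We put $\tau=-\log(T-t)$ and consider large $\tau$.

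By Newton's formula,
$$\overline W(r,t)=c_n\int\max(r,|z|)^{2-n}u(z,t)\,dz. \tag{4.2}$$
So $\overline W$ decreases in $r$, and $r^{n-2}\overline W$ increases to $c_n\int u$.

**Proposition 4.1.** *There is $c_1>0$ such that $|\log(W/\overline W)|\le Ce^{-c_1\tau}$ on $\mathbb R^n$.*

### Moving spheres

For a ball $B=B(z,\rho)$, let $x^*$ be the inverse of $x$ in $\partial B$, and put
$$W^B(x,t)=\Big(\frac\rho{|x-z|}\Big)^{n-2}W(x^*,t).$$
Call $B$ *good* at time $t$ if $W\le W^B$ in $B$. Equivalently, $W^B\le W$ outside $B$.

Since $(n-2)p<n+2$, outside $B$ we have
$$-\Delta W^B=\Big(\frac\rho{|x-z|}\Big)^{n+2}u(x^*)\le\Big(\frac\rho{|x-z|}\Big)^{(n-2)p}u(x^*)=(-W^B_t)^p.$$
By comparison, **a good ball remains good at all later times.**

**Lemma 4.2.** (i) *There is $C_0$ such that $B$ is good at $t=0$ whenever $\rho\ge1$ and $C_0\rho^{1-\kappa}\le\operatorname{dist}(0,B)\le\rho$.*

(ii) *There is $c(n)>0$ such that $B$ is good at time $t$ whenever $\rho^2\|u(t)\|_\infty\le c(n)W(z,t)$.*

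*Proof.* Let $P(x)=(\rho^2-|x-z|^2)/\rho$. For $x\in B$, a direct computation gives
$$(W^B-W)(x)=c_n\int J\,u(y)\,dy,\qquad J=\big(|x-y|^2+P(x)P(y)\big)^{1-\frac n2}-|x-y|^{2-n}.$$
By convexity,
$$J\ge-\tfrac{n-2}2P(x)P(y)|x-y|^{-n}. \tag{4.3}$$
In particular $J\ge0$ for $y\notin B$. For $y\in B$ we also have
$$J\ge-CP(x)|x-y|^{1-n}. \tag{4.4}$$
If $P(x)\ge|x-y|$, this follows from $J\ge-|x-y|^{2-n}$. Otherwise $P(y)\le3|x-y|$, and (4.3) applies.

(i) Let $d_B=\operatorname{dist}(0,B)$ and take $C_0\ge2$. By (4.3), the unit ball contributes at least $cP(x)d_B|x|^{-n}$ to the integral.

For $y\in B$, use (4.4) where $|x-y|\le|x|/2$. Elsewhere use (4.3) with $P(y)\le2|y|$. By (4.1) and $B\subset B_{3\rho}$, these points contribute at least $-CP(x)\rho^{1-\kappa}|x|^{-n}$. The sum is nonnegative if $C_0$ is large.

(ii) By (4.4), $B$ contributes at least $-CP(x)\rho\|u\|_\infty$. By (4.3), the set $|y-z|>2\rho$ contributes at least $cP(x)\rho^{-1}\big(W(z)-C\rho^2\|u\|_\infty\big)$. ∎

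**Lemma 4.3.** *There is $R_0\ge1$ such that $|W/\overline W-1|\le C|x|^{-\kappa/2}\le\frac12$ for $|x|\ge R_0$ and $0\le t<T$.*

*Proof.* Let $r$ be large, $\eta=r^{-\kappa/2}$, $|y|=r$ and $|x|=(1+\eta)r$. There is a ball $B\ni x$ of radius $\rho=r/\eta$ with $x^*=y$. It lies in the half-space of points closer to $x$ than to $y$. Hence $\eta r/2\le d_B\le2r$.

Since $\eta r/\rho^{1-\kappa}=r^{\kappa^2/2}$, Lemma 4.2(i) shows that $B$ is good at all times. Also $\rho/|x-z|=|y-z|/\rho\le1+3\eta$. Therefore
$$\max_{|x|=(1+\eta)r}W\le(1+C\eta)\min_{|y|=r}W.$$
Combine this with $\overline W(r)\le(1+\eta)^{n-2}\,\overline W((1+\eta)r)$. ∎

### The solution spreads

**Lemma 4.4.** *For $t$ near $T$,*
$$u\le C(T-t)^\mu\min\{e^{-c\tau},|x|^{-2\mu}\}, \tag{4.5}$$
$$W\le C(T-t)^\mu e^{-c\tau},\qquad \overline W\ge e^{-C\tau}(1+r)^{2-n}. \tag{4.6}$$

*Proof.* Let
$$I=\int uW=\|\nabla W\|_2^2,\qquad Y=\int uv=\int\nabla v\cdot\nabla W,\qquad Q=YI^{-(1+m)/2}.$$
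Then $I'=-2Y$ and $Y'=-(1+m)\|\nabla v\|_2^2$. The decay (4.1) justifies these identities, in integrated form, by a cutoff argument. With $\phi=v-(Y/I)W$ they give
$$(\log Q)'=-(1+m)\|\nabla\phi\|_2^2/Y,\qquad (I^{(1-m)/2})'=-(1-m)Q. \tag{4.7}$$
So $Q$ is nonincreasing and $I^{(1-m)/2}\le(T-t)Q$. Hence $Y\le Q^{2\mu}(T-t)^{(1+m)\mu}$. The smoothing estimate in (F3), with $h=T-t$, gives
$$\|u(t)\|_\infty\le C(T-t)^\mu\, Q(2t-T)^{4\mu\vartheta}. \tag{4.8}$$

The mass bound in (F3) gives $\overline W\le C(T-t)^\mu r^{-\nu}$. By Lemma 4.3 and (2.2), $u\le C(T-t)^\mu|x|^{-2\mu}$ for $|x|\ge R_0$. By (4.8) this bound holds everywhere. Consequently $\||x|u\|_2^2\le C(T-t)Y$.

Integration by parts gives $\int u\,x\cdot\nabla v=-\frac n{p+1}Y$. Symmetrizing the Newtonian kernel gives $\int u\,x\cdot\nabla W=-\frac{n-2}2I$. Therefore, by Hardy's inequality,
$$\Big|\frac{n-2}2-\frac n{p+1}\Big|\,Y=\Big|\int u\Big(x\cdot\nabla\phi+\frac{n-2}2\phi\Big)\Big|\le C\sqrt{(T-t)Y}\,\|\nabla\phi\|_2 .$$
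The constant on the left is nonzero because $m\ne m_s$. By (4.7), $(\log Q)'\le-c/(T-t)$, so $Q\le Ce^{-c\tau}$. With (4.8) this proves (4.5). Convolving (4.5) with $\Gamma$ gives the first bound in (4.6).

For the second, note that $\Phi_*(T'-t)^\mu|x|^{-\nu}$ solves (2.1) for $x\ne0$. Since $u$ does not vanish at any $T'<T$, comparison shows that at each time some $x$ satisfies
$$W(x,t)\ge\tfrac12\Phi_*(T-t)^\mu|x|^{-\nu}.$$
The upper bound just proved forces $|x|\ge R_0$, and (4.1) forces $|x|\le e^{C\tau}$. By Lemma 4.3, $\overline W(|x|,t)\ge e^{-C\tau}$. The monotonicity of $\overline W$ and of $r^{n-2}\overline W$ completes the proof. ∎

*Proof of Proposition 4.1.* Let $t_j=T-e^{-j}$ and $w_j=e^{\mu j}\|W(t_j)\|_\infty$. By (4.6), $e^{-Cj}\le w_j\le Ce^{-cj}$. So for each large $N$ there is $j\in[N/2,N]$ with $w_{j-1}\le C'w_j$, where $C'$ is independent of $N$.

By (2.2), $e^{\mu j}\|u(t_j)\|_\infty\le Cw_{j-1}^p$. Hence at time $t_j$,
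$$\|u\|_\infty\le\delta^2\|W\|_\infty\qquad\text{with }\delta=e^{-cN}.$$
By interpolation, $\|\nabla W\|_\infty\le C\delta\|W\|_\infty$. Outside $B_{R_0}$ we have $W\le2\overline W\le2W(0)$. Together these bounds give $\|W\|_\infty\le2W(0)$. They then give $W\ge\frac14\|W\|_\infty$ on $B_{2\rho}$, where $\rho=c'/\delta$ and $c'$ is small.

By Lemma 4.2(ii), every ball of radius $\rho$ centred in $B_{2\rho}$ is good for $t\ge t_j$. On the boundary of a good ball, the outer normal derivative satisfies $\partial_{\mathbf n}W\ge-\frac{n-2}{2\rho}W$. Hence $|\nabla\log W|\le C/\rho$ in $B_\rho$ for $t\ge t_N$.

Use this bound for $|x|\le\sqrt\rho$, and Lemma 4.3 for $|x|\ge\sqrt\rho$. ∎

## 5. Sign changes and the proof of Theorem 1

### Two general tools

The *word* of a continuous function on a compact interval is the longest alternating sequence of strict signs that it takes from left to right.

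Let $f$ be continuous on a closed rectangle, with time as the vertical direction. Call a point *anchored* if it can be joined to the bottom side by a path on which $f\ne0$. Paths of opposite signs are disjoint, so the Jordan curve theorem gives the following.

**(S)** *Suppose anchored points of alternating signs are met in order when going up the left side, along the top, and down the right side. Then $f$ takes the same signs in the same order on the bottom side.*

**Lemma 5.1.** *Let $\Omega=\mathbb R^n$, or let $\Omega$ be a ball centred at $0$ and $m<m_s$. Let $K=K_{0,\lambda,T}$, where $T$ is the extinction time of $u$. Suppose that $W/\overline W\to1$ uniformly and $W(0,t)/K(0,t)\to1$ as $t\uparrow T$. Then $W/K\to1$ locally uniformly in $y=x/\ell(t)$.*

*Proof.* Given $t_j\uparrow T$, rescale so that $K$ becomes $K_{0,1,0}$ and $t_j$ becomes $-1$. The rescaled domains exhaust $\mathbb R^n\times(-\infty,0)$.

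Since $W\le2W(0,t)$, the rescaled potentials $W_j$ are bounded on compact time intervals. By (2.2), so are the $v_j$. Hence $W_j\ge c$ near $x=0$. Being positive and superharmonic, the $W_j$ are then bounded below on compact sets. By (2.2), so are the $v_j$.

A subsequence therefore converges smoothly to a radial solution $W_\infty$ of (2.1). It is analytic in $x$ and satisfies $W_\infty(0,t)=K(0,t)$ for all $t<0$.

The difference $z=W_\infty-K$ solves $a z_t=\Delta z$ with $a$ smooth. Suppose $z=c(t)r^{2i}+O(r^{2i+2})$ for some $i\ge1$. Then $az_t=O(r^{2i})$, whereas
$$\Delta z=2i(2i+n-2)c(t)r^{2i-2}+O(r^{2i}).$$
So $c\equiv0$. By induction all Taylor coefficients of $z$ at the origin vanish, and $z\equiv0$. ∎

### A Sard estimate

We return to the setting of Section 4. Let $s=\log r$ and $K_\sigma=K_{0,e^\sigma,T}$, and define
$$w(s,\tau)=\frac{r^\nu\overline W}{(T-t)^\mu},\qquad g=\log w,\qquad f_\sigma=\log\frac{\overline W}{K_\sigma}=g(s,\tau)-\psi(s-\sigma-\beta\tau).$$
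By (4.1) and (4.2), $f_\sigma$ extends continuously to $s\in[-\infty,\infty]$, and
$$f_\sigma(-\infty,\tau)=f_0(-\infty,\tau)+\nu\sigma,\qquad f_\sigma(+\infty,\tau)=f_0(+\infty,\tau)-\nu'\sigma. \tag{5.1}$$
Jensen's inequality $\bar v^{\,p}\le\bar u$ reads
$$0\le(\mu w-w_\tau)^p\le\nu\nu'w-bw_s-w_{ss}. \tag{5.2}$$
From (4.2) and (5.2),
$$-\nu'\le g_s\le\nu,\qquad g_{ss}\le C. \tag{5.3}$$
From (4.1), (4.2) and (4.6),
$$g=\min(\nu s,-\nu's)+O(\tau),\qquad |g_s-\nu|\le e^{C\tau+2s},\qquad |g_s+\nu'|\le e^{C\tau-\kappa s}. \tag{5.4}$$

Put $\varepsilon_N=e^{-c_1N/2}$. For $\tau\in[N,N+1)$, call $(\sigma,\tau)$ *regular* if $|f_\sigma(\cdot,\tau)|>\varepsilon_N$ at $s=\pm\infty$ and at every critical point of $f_\sigma(\cdot,\tau)$.

**Lemma 5.2.** *For large $N$, the irregular pairs in $[-N^2,N^2]\times[N,N+1)$ have measure at most $e^{-cN}$.*

*Proof.* Write $\varepsilon=\varepsilon_N$, $\eta=\varepsilon^{1/4}$, $S=N^3$ and $s_0=\sigma+\beta\tau$. Let $s$ be a point at which regularity fails. There are three cases.

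*Case 1: $|s|\ge S$.* In this range $|\partial_sf_\sigma|\le e^{-c|s|}$, by (5.4) and the exponential convergence of $\psi'$. So $|f_\sigma|\le2\varepsilon$ at one of the two ends. By (5.1), for each $\tau$ such $\sigma$ have measure at most $C\varepsilon$.

*Case 2: $|s|<S$ and $|s-s_0|\ge\eta$.* Fix $\tau$. Divide $[-S,S]$ into at most $CS\eta^{-2}$ intervals $J_i$ of length at most $\eta^2$, with left endpoints $s_i$. Let $o_i=\int_{J_i}|g_{ss}|$. By (5.3), $\sum o_i\le CS$.

If $s\in J_i$, then since $s$ is a critical point,
$$|f_\sigma(s_i,\tau)|\le C\varepsilon+\eta^2o_i,\qquad |s_i-s_0|\ge\eta/2.$$
The second condition confines $\sigma$ to two half-lines. On each of them $|\partial_\sigma f_\sigma(s_i,\tau)|\ge c\eta$, by (2.6). So such $\sigma$ have total measure at most
$$C\eta^{-1}\sum_i(\varepsilon+\eta^2o_i)\le CS\eta.$$

*Case 3: $|s-s_0|<\eta$.* Then $|w(s_0,\tau)-\Phi(0)|\le C\eta$. The map $(\sigma,\tau)\mapsto(s_0,\tau)$ preserves measure, so it suffices to estimate the measure of
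$$\Sigma=\{|w-\Phi(0)|\le C\eta\}\cap\big([-S,S]\times[N,N+1]\big).$$

By (4.5), $w$, $w_s$ and $w_\tau$ are bounded. Hence $w\ge\Phi(0)/2$ in a neighbourhood of fixed size of each point of $\Sigma$. There, (4.5), (2.2) and Proposition 4.1 give $u\asymp(T-t)^\mu|x|^{-2\mu}$. After rescaling, interior estimates bound all derivatives of $w$ uniformly in a smaller fixed neighbourhood.

Since $\Phi''(0)<0$, (2.4) gives $(\mu\Phi(0))^p>\nu\nu'\Phi(0)$. So (5.2) forces
$$\max\{|w_\tau|,|w_s|,|w_{ss}|\}\ge c\quad\text{on }\Sigma.$$
Cover $\Sigma$ by $CS$ squares of small fixed size, each meeting $\Sigma$. On each square, one of these three derivatives has modulus at least $c/2$ throughout. A function of one variable with $|h'|\ge c$ or $|h''|\ge c$ on an interval satisfies $|\{|h|\le C\eta\}|\le C'\sqrt\eta$ there. Hence $|\Sigma|\le CS\sqrt\eta$. ∎

**Lemma 5.3.** *Let $N$ be large, $N\le\tau'<\tau''\le N+2$ and $\sigma\in\mathbb R$. Every point of $[-\infty,\infty]\times[\tau',\tau'']$ at which $|f_\sigma|>\varepsilon_{N+1}$ is anchored.*

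*Proof.* Let $\mathcal C$ be a component of $\{f_\sigma>0\}$ that misses the bottom side. Put $\mathcal O=\{(x,t):(\log|x|,\tau)\in\mathcal C\}$.

On the parabolic boundary of $\mathcal O$ we have $\overline W=K_\sigma$. By Proposition 4.1, $W\le e^\delta K_\sigma$ there, with $\delta=Ce^{-c_1N}$. By (2.5), a suitable time translate $K^+$ of $K_\sigma$ satisfies
$$e^\delta K_\sigma\le K^+\le e^{C\delta}K_\sigma\qquad\text{for }\tau\in[N,N+2].$$
Comparison gives $W\le K^+$ in $\mathcal O$. So $f_\sigma\le C\delta<\varepsilon_{N+1}$ on $\mathcal C$. Negative components are treated in the same way. ∎

### Proof of Theorem 1

Let $E_N$ be the set of $\sigma\in[-N^2,N^2]$ that have no regular time in $[N,N+1)$. By Lemma 5.2, $|E_N|\le e^{-cN}$. For large $N_0$, call $\sigma$ *admissible from $N_0$* if $|\sigma|\le N_0^2$ and $\sigma\notin\bigcup_{N\ge N_0}E_N$. By the Borel–Cantelli lemma, almost every $\sigma$ is admissible from some $N_0$.

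*Step 1: the words stabilize.* Let $\sigma$ be admissible and choose regular times $\tau_N\in[N,N+1)$. The function $f_\sigma(\cdot,\tau_N)$ has finitely many zeros, all simple. Each of its nodal intervals contains a point where $|f_\sigma|>\varepsilon_N$. Let $\mathsf w_N$ be its word.

By Lemma 5.3 and (S), $\mathsf w_{N+1}$ is a subsequence of $\mathsf w_N$. Hence $\mathsf w_N$ is eventually constant.

Each $\mathsf w_N$ has at least two letters. Otherwise $|f_\sigma(\cdot,\tau_N)|>\varepsilon_N$ everywhere. By Proposition 4.1, either $W\ge e^{\varepsilon_N/2}K_\sigma$ everywhere or $W\le e^{-\varepsilon_N/2}K_\sigma$ everywhere at that time. Comparison with a time translate of $K_\sigma$ would then show that the extinction time of $u$ is not $T$.

Suppose that $\mathsf w_N=\mathsf w_{N+1}$ and that this word begins with $+$. Then
$$f_\sigma(-\infty,\tau)\ge-\varepsilon_{N+1}\qquad\text{for }\tau_N\le\tau\le\tau_{N+1}. \tag{5.5}$$
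Otherwise the left side would contain an anchored negative point, and by (S) the word $\mathsf w_N$ would be longer than $\mathsf w_{N+1}$. The analogous statements hold for the other sign and for the other end.

*Step 2: two-sided bounds.* Fix a large $N_0$. Since $\sum_{N\ge N_0}|E_N|<1$, we can choose $\sigma_\pm$, admissible from $N_0$, with $\pm\sigma_\pm\in[N_0^2/2,N_0^2]$.

Consider $f_{\sigma_+}$ at time $\tau_{N_0}$. Let $s_0=\sigma_++\beta\tau_{N_0}$ and $s_1=C_3N_0$, with $C_3$ a large constant independent of $N_0$. From (5.4), (2.6) and $\psi=\min(\nu s,-\nu's)+O(1)$ we obtain:

* $f_{\sigma_+}>0$ on $[-\infty,s_1]$;
* $\partial_sf_{\sigma_+}<0$ on $[s_1,s_0]$;
* $f_{\sigma_+}<0$ on $[s_0,\infty]$.

So the word is $(+,-)$. Symmetrically, the word for $\sigma_-$ is $(-,+)$. By Step 1 these words never change.

By (5.5) and its analogues, $f_0(-\infty,\tau)$ is bounded and $f_0(+\infty,\tau)$ is bounded above. Hence
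$$W\le2\overline W\le2\min\Big\{W(0,t),\,c_nr^{2-n}\int u\Big\}\le CK_{0,1,T}. \tag{5.6}$$

*Step 3: convergence.* By Step 1 and (5.1), for almost every $\sigma$,
$$\liminf_{\tau\to\infty}f_0(-\infty,\tau)\ge-\nu\sigma\qquad\text{or}\qquad\limsup_{\tau\to\infty}f_0(-\infty,\tau)\le-\nu\sigma.$$
So the bounded function $f_0(-\infty,\tau)$ converges. That is, $W(0,t)/K(0,t)\to1$ for some $K=K_{0,\lambda,T}$.

By Lemma 5.1, $W/K\to1$ locally uniformly in $y$. Since $k/\Psi\to0$ at infinity, (5.6) gives $d(K,t)\to0$. Propositions 3.2 and 3.3 now yield (1.2). The centre remains $\xi=0$ because $\beta>0$. ∎

## 6. Proofs of Theorems 2 and 3

Throughout this section $m<m_s$, so $\beta<0$.

### Theorem 2

(i) Let $K=\Gamma*U$. The hypothesis gives $|W-K|\le C\varepsilon(1+|x|)^{-\theta}$ at $t=0$. Apply Proposition 3.3 in setting (a).

(ii) Let $D=\{x_1>0\}$. Let $\chi\in C_c^\infty(D)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $e_1$. Let $u_0$ be the even extension of $\chi\,U_{e_1,\lambda_0,1}(\cdot,0)$ across $\partial D$. At $t=0$,
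$$|W-K_{e_1,\lambda_0,1}|\le C\lambda_0^{\nu'}(1+|x-e_1|)^{2-n}\quad\text{in }D.$$
Hence $d\le C\lambda_0^{\theta'}$, while $R=1/\lambda_0$. So (3.1) holds in setting (c) for small $\lambda_0$. Proposition 3.3 and symmetry give the claim with $\xi'=\mathsf r\xi$. ∎

### Theorem 3(i)

Let $u_0\in\mathcal A$. Integrating the $m$-th power of (1.3) in time gives (3.6). Hence $d(K,t)\to0$, and also $R(K,t)\to\infty$. Fix $t_0$ with $d(K,t_0)\le\varepsilon_0/2$ and $R(K,t_0)^{-\theta'}\le\varepsilon_0^2$.

Let $u_0'$ be another datum, with potential $W'$. Comparison with $W\pm\text{const}$ gives, for $q>n/2$,
$$\|(W'-W)(t_0)\|_\infty\le\|(W'-W)(0)\|_\infty\le C\|u_0'-u_0\|_q .$$
Since $\Omega$ is bounded, $W'$ satisfies (3.1) when $\|u_0'-u_0\|_q$ is small. Proposition 3.3 gives $u_0'\in\mathcal A$. ∎

### Theorem 3(ii)

Let $u_0\ge0$ be bounded, with extinction time $T_1$. Fix $\xi_0\in\Omega$ and $T_0>T_1$. Put $K^\lambda=K_{\xi_0,\lambda,T_0}$, and let $W^\lambda$ correspond to the datum
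$$u_0^\lambda=u_0+U_{\xi_0,\lambda,T_0}(\cdot,0).$$
For $q<q_*$ we have $\|u_0^\lambda-u_0\|_q\le C\lambda^{n/q-2\mu}\to0$ as $\lambda\to0$.

On the parabolic boundary, $|W^\lambda-K^\lambda|\le C$ uniformly for small $\lambda$. By comparison this bound persists up to time $T_1$. Comparison also gives $W^\lambda\le W+K^\lambda(\cdot,0)$. Since $W(\cdot,T_1)=0$, we get $W^\lambda\le CK^\lambda$ at time $T_1$. Therefore
$$d(K^\lambda,T_1)\le C\sup_y\frac{\min\{\lambda^\nu,k(y)\}}{\Psi(y)}\to0,\qquad R(K^\lambda,T_1)\to\infty.$$
By Propositions 3.2 and 3.3, $u_0^\lambda\in\mathcal A$ for small $\lambda$. Its concentration point tends to $\xi_0$, and its extinction time tends to $T_0$. ∎

### Theorem 3(iii)

Let $\Omega=B_1$. After a time shift, $W(\cdot,0)$ is analytic in $B_1$ and $C^1$ up to the boundary. It satisfies $W\ge c(1-r)$ and $|W_r|\le Cr$.

Let $Z$ be the potential of another radial Dirichlet solution, or a King potential centred at $0$. For the function $W-Z$ on $[0,1]\times[t',t'']$, every point where it is nonzero is anchored. This follows from comparison, because on the side $r=1$ the function is identically zero or everywhere negative. By (S), its word at a later time is a subsequence of its word at an earlier time.

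*Upper bound at the origin.* Take $W^\lambda$ from the proof of (ii), applied to the zero datum with $\xi_0=0$ and $T_0=T$. Its extinction time $T_\lambda$ tends to $T$, and $W^\lambda(r,0)=K^\lambda(r,0)-K^\lambda(1,0)$. Consider the solutions
$$Z_A(x,t)=AW^\lambda(x,A^{m-1}t),\qquad \tfrac12\le A\le2.$$
They vanish at time $A^{1-m}T_\lambda$.

For small $\lambda$, the word of $W-Z_A$ at $t=0$ is $(-,+)$. To check this, fix a large $C_4$ and a small $\eta$. For small $\lambda$ we have $Z_A>W$ on $[0,C_4\lambda]$ and $Z_A<W$ on $[\eta,1)$. In between,
$$r\partial_r\log Z_A\le-\tfrac{n-2}2<r\partial_r\log W.$$

If $A^{1-m}T_\lambda>T$, comparison shows that $W\ge Z_A$ cannot hold throughout the ball at any time before $T$. So the word always begins with $-$, and $W(0,t)\le Z_A(0,t)$. Letting $A^{1-m}T_\lambda\downarrow T$ gives $W(0,t)\le C(T-t)^\gamma$.

*Lower bound at the origin.* For all large $\lambda_+$ and all $T'\in[T/2,T]$, the function $K_{0,\lambda_+,T'}(\cdot,0)$ is small in $C^1(\overline{B_1})$. So the initial word of $W-K_{0,\lambda_+,T'}$ is $(+,-)$.

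If $T'<T$, the letter $+$ cannot disappear before time $T'$, since $u$ would then vanish by $T'$. Letting $T'\uparrow T$ gives $W(0,t)\ge c(T-t)^\gamma$.

*Convergence.* For every $\lambda$, the initial word of $W-K_{0,\lambda,T}$ is finite, because this function is analytic and is negative near $r=1$. So its word is eventually constant, and $W(0,t)-K_{0,\lambda,T}(0,t)$ eventually stops changing sign. Together with the two bounds, this shows that $W(0,t)/K(0,t)\to1$ for some $K=K_{0,\lambda_*,T}$. By Lemma 5.1, $W/K\to1$ locally uniformly in $y$.

Take a large $\lambda_+>\lambda_*$ and put $K^+=K_{0,\lambda_+,T}$. As $|y|\to\infty$, $K^+/K\to(\lambda_+/\lambda_*)^{\nu'}>1$. So for $t$ near $T$ we have $W<K^+$ at some fixed large $|y|=y_0$. The word of $W-K^+$ is a subsequence of $(+,-)$, so $W\le K^+\le CK$ for all $|y|\ge y_0$.

Hence $d(K,t)\to0$ and $R(K,t)\to\infty$. Proposition 3.3 gives (1.3). ∎
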